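# The Brezis–Nirenberg problem in low dimensions without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth bounded domain of dimension $N\ge4$, the Brezis–Nirenberg problem has infinitely many sign-changing solutions for almost every $\lambda>0$. In dimensions $4,5,6$, infinitely many solutions were previously known only on symmetric domains. On every smooth bounded domain of dimension $3$, the problem has sign-changing solutions for all small $\lambda>0$, and their number tends to infinity as $\lambda\to0$.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a smooth bounded domain and let $p=2N/(N-2)$. The problem of Brezis and Nirenberg [BN] is
$$-\Delta u=\lambda u+|u|^{p-2}u,\qquad u\in H^1_0(\Omega).\tag{BN}$$
Its solutions are the critical points of
$$J_\lambda(u)=I(u)-\frac\lambda2\int u^2,\qquad I(u)=\frac12\int|\nabla u|^2-\frac1p\int|u|^p .$$

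### Previous results

For $N\ge7$, Devillanova and Solimini [DS1] proved that (BN) has infinitely many solutions for every $\Omega$ and every $\lambda>0$. Schechter and Zou [SZ] obtained infinitely many sign-changing ones.

For $N=4,5,6$ the compactness behind these results fails. On a ball there are no radial sign-changing solutions for small $\lambda$ [ABP]. Infinitely many solutions are known on suitably symmetric domains [FJ]. On general domains the known results give only finitely many [CFS, DS2, CW, CSZ], and the existence of one solution for every $\lambda>0$ was completed for $N=4$ only in 2026 [HLWW]. Li, Vaira, Wei and Wu [LVWW, Open questions 2 and 4] ask whether a general domain with $N\le6$ carries infinitely many sign-changing solutions, with arbitrarily large energy.

For $N=3$, a strictly star-shaped domain carries no positive solution for small $\lambda$ [BN]. Brezis [B, Open Problem 1.1] asked whether the ball carries any nontrivial solution in that range. Sun, Wei and Yang found infinitely many on the ball for every $\lambda>0$ [SWY1], and treated small $\lambda$ under weaker symmetry assumptions [SWY2]. They pose the case of general domains as an open problem.

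### New results

**Theorem 1.** *Let $N\ge4$ and let $\Omega$ be any smooth bounded domain. For almost every $\lambda>0$, problem (BN) has a sequence of sign-changing solutions $u_n$ with*
$$J_\lambda(u_n)\to\infty,\qquad \|u_n\|_{L^2}\to0 .$$

**Theorem 2.** *Let $N=3$ and let $\Omega$ be any smooth bounded domain. For every $k\ge1$ there is $\lambda^{(k)}>0$ such that (BN) has at least $k$ pairs of sign-changing solutions for every $\lambda\in(0,\lambda^{(k)})$.*

Theorem 1 answers the questions of [LVWW] in dimensions $4,5,6$ outside a null set of $\lambda$. We do not prove that this null set is empty. Theorem 2 settles the existence question for small $\lambda$ on all smooth bounded three-dimensional domains. It does not prove the stronger conjecture of [SWY1], that strictly star-shaped domains carry infinitely many solutions for every $\lambda>0$.

### Method

Manna and Manna [MM] reach low dimensions on hyperbolic space by using a change of sign to cancel the far field of a concentrating profile. They impose the cancellation by a symmetry group. A related Kelvin inversion at a nodal point appears in [SWY1]. We use such cancellations without symmetry.

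For Theorem 2 we minimize over the whole conformal group, and the cancellation gives the strict inequality needed for compactness.

For Theorem 1 the profile is a row of $m$ bubbles with alternating signs. Their tails cancel, which makes our estimates uniform in $m$. The alternation is forced by a mod 2 degree. This gives a min-max level that is almost independent of $\lambda$ when $m$ is large. The monotonicity trick [St, J] then gives solutions with small $L^2$ norm, and a Pohozaev argument shows that they are nonzero.

### Notation

We write $|\cdot|_q$ for the $L^q$ norm, $D=D^{1,2}(\mathbb R^N)$ with $\|u\|=|\nabla u|_2$, and $H=H^1_0(\Omega)\subset D$. Put
$$T_{\mu,\xi}w(x)=\mu^{-(N-2)/2}w((x-\xi)/\mu).$$
Let $U=c_N(1+|x|^2)^{-(N-2)/2}$ solve $-\Delta U=U^{p-1}$, and put $U_{\mu,\xi}=T_{\mu,\xi}U$ and $\beta=I(U)$. We assume $0\in\Omega$ and fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on a ball $B_{r_0}$. In Sections 2–5, $N\ge4$.

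## 2. No blow-up with zero weak limit

**Lemma 3.** *Let $\lambda>0$ not be a Dirichlet eigenvalue. Let $f_j\in C^1(\mathbb R)$ and $F_j(s)=\int_0^sf_j$ satisfy*
$$|f_j(s)|\le C|s|^{p-1},\qquad sf_j(s)\le pF_j(s).$$
*If $u_j\in H\setminus\{0\}$ solve $-\Delta u_j=\lambda u_j+f_j(u_j)$, then $u_j$ does not converge weakly to $0$ in $H$.*

*Proof.* Suppose $u_j\rightharpoonup0$. By standard regularity, $u_j\in C^2(\overline\Omega)$. Along a subsequence, $|u_j|^p\,dx$ converges to a finite measure, and $v_j=u_j/|u_j|_2\rightharpoonup v$ in $L^2$. Let $\mathcal S\subset\overline\Omega$ be the finite set of atoms of mass at least $\varepsilon_0$, where $\varepsilon_0$ is a small constant.

If $\varphi$ is supported in a small ball about a point outside $\mathcal S$, testing with $\varphi^2u_j$ gives, for large $j$,
$$\|\varphi u_j\|^2\le\int(|\nabla\varphi|^2+\lambda\varphi^2)u_j^2+C\varepsilon_0^{2/N}\|\varphi u_j\|^2 .$$
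Absorbing the last term and using a partition of unity, we get, for large $j$,
$$\|\varphi v_j\|\le C_\varphi\,|v_j|_{L^2(\operatorname{supp}\varphi)}\qquad\text{for each }\varphi\in C_c^\infty(\mathbb R^N\setminus\mathcal S).\tag{2.1}$$
Hence, away from $\mathcal S$, $v_j\to v$ in $L^2$. Also, away from $\mathcal S$,
$$|f_j(u_j)|/|u_j|_2\le C|u_j|_2^{p-2}|v_j|^{p-1}\to0\quad\text{in }L^1 .$$

Let $\psi$ be a Dirichlet eigenfunction with eigenvalue $\lambda'$. Let $\chi_\rho$ be a standard cutoff that vanishes within distance $\rho$ of $\mathcal S$ and equals $1$ beyond distance $2\rho$. Passing to the limit in the equation gives $\int_\Omega v\,(-\Delta-\lambda)(\chi_\rho\psi)=0$. The terms containing derivatives of $\chi_\rho$ are bounded by
$$C\rho^{N/2-2}\,|v|_{L^2(\{\operatorname{dist}(\cdot,\mathcal S)<2\rho\})}.$$
This tends to $0$ with $\rho$, because $N\ge4$. Thus $(\lambda'-\lambda)\int v\psi=0$ for every $\psi$, so $v=0$. By (2.1) and the Sobolev inequality, for every neighbourhood $O$ of $\mathcal S$,
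$$\int_{\Omega\setminus O}\big(|\nabla u_j|^2+u_j^2+|u_j|^p\big)=o(|u_j|_2^2).\tag{2.2}$$

As in [DS1], we centre the Pohozaev identity outside $\Omega$ at boundary points. Let $\mathbf n$ be the outer normal. For $z\in\mathcal S$ put $y_z=z$ if $z\in\Omega$, and $y_z=z+\mathbf n(z)$ if $z\in\partial\Omega$. Take cutoffs $\varphi_z\ge0$, equal to $1$ near $z$, with small disjoint supports. Set $\varphi=\sum\varphi_z$ and $X(x)=\sum\varphi_z(x)(x-y_z)$. Then $X\cdot\mathbf n\le0$ on $\partial\Omega$.

For $u=u_j$, multiplying the equation by $X\cdot\nabla u$ and by $\varphi u$ gives
$$\int_\Omega\Big[DX(\nabla u,\nabla u)+\operatorname{div}X\,\Big(\frac\lambda2u^2+F_j(u)-\frac12|\nabla u|^2\Big)\Big]=\frac12\int_{\partial\Omega}|\nabla u|^2X\cdot\mathbf n\le0,$$
$$\int_\Omega\Big[\varphi\big(|\nabla u|^2-\lambda u^2-uf_j(u)\big)+u\nabla u\cdot\nabla\varphi\Big]=0 .$$
Add $(N-2)/2$ times the second identity to the first. Near $\mathcal S$ the integrand becomes
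$$\lambda u^2+\tfrac{N-2}2\big(pF_j(u)-uf_j(u)\big)\ge\lambda u^2 .$$
By (2.2), $\lambda|u_j|_2^2\le o(|u_j|_2^2)$, a contradiction. ∎

## 3. Alternating chains

Fix an interval $[\lambda_-,\lambda_+]\subset(0,\infty)$ containing no eigenvalue. Let $E$ be the span of the eigenfunctions with eigenvalue below $\lambda_-$, possibly $\{0\}$. Let $\Pi$ be the $L^2$-projection onto $E$.

Let $\mathcal T\cong\mathbb R^{N+2}$ be spanned by $U$ and the derivatives of $U_{\mu,\xi}$ in $(\mu,\xi)$ at $(1,0)$. The spectral gap of the bubble [BE] says that $(p-1)\int U^{p-2}w^2\le q_0\|w\|^2$ for $w\in\mathcal T^\perp$, with some $q_0<1$.

Since $C_c^\infty$ is dense in $D^*$, we can approximate the orthogonal projection onto $\mathcal T$ in norm by a map $\ell:D\to\mathbb R^{N+2}$ whose components are integrals against $C_c^\infty$ functions. For a close enough approximation, $\ell|_{\mathcal T}$ is invertible, and there is $q<1$ such that
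$$(p-1)\int U^{p-2}w^2\le q\|w\|^2\quad\text{if }w\in D,\ \ell(w)=0.\tag{3.1}$$
Enlarging $q<1$, we also have
$$\lambda_+|u|_2^2\le q\|u\|^2\quad\text{if }u\in H,\ \Pi u=0.\tag{3.2}$$

Let $B^*$ be an open ball containing the closed $1$-neighbourhood of $\Omega$, and let $m\ge2$. A *chain* is a tuple $z=(\mu,\xi_0,\dots,\xi_{m-1})$, where $\mu>0$ and the $\xi_i\in B^*$ lie in strictly increasing order on a line parallel to $e_1$. Chains form an open subset $Z_m$ of $\mathbb R^{m+N}$. Put
$$V_z=\sum_i(-1)^iU_{\mu,\xi_i},\qquad \varepsilon(z)=\sum_{i=0}^{m-2}\Big(\frac{\mu}{|\xi_{i+1}-\xi_i|}\Big)^{N-2}.$$
If $\varepsilon(z)\le1$, every gap is at least $\mu$, so $\mu\le C/m$. For $u\in H$ define
$$\varrho(u,z)^2=\varepsilon(z)+\|u-V_z\|^2,$$
$$\Phi(u,z)=\Big(\big(\ell(T_{\mu,\xi_i}^{-1}(u-V_z))\big)_{0\le i<m},\ \Pi u\Big)\in\mathbb R^{(N+2)m}\times E .$$

**Lemma 4.** *There are $c_0,r_1>0$ independent of $m$, and numbers $\delta_m\to0$, such that $\Phi(u,z)=0$ and $\varrho(u,z)\le r_1$ imply*
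$$J_{\lambda_+}(u)\ge m\beta+c_0\,\varrho(u,z)^2-\delta_m .$$

*Proof.* Write $V=V_z$, $w=u-V$ and $\varepsilon=\varepsilon(z)$. Steps 1 and 2 are scale invariant, so there we take $\mu=1$. In these steps $o(\cdot)$ refers to $\varepsilon\to0$, and all estimates are uniform in $m$.

*Step 1: the chain.* Put $U_i=U_{1,\xi_i}$, with $U_i=0$ for indices out of range, and $d_i=|\xi_{i+1}-\xi_i|$. Let $S_i$ be the set of points whose nearest centre is $\xi_i$. At each point of $S_i$, the value of $U_j$ decreases as $j$ moves away from $i$ in either direction. By the alternating series estimate, $(-1)^iV=U_i-R_i$ on $S_i$, where
$$0\le U_{i+1}-U_{i+2}\le R_i\le Y_i:=U_{i-1}+U_{i+1}\le2U_i .$$
In particular,
$$|V|\le W:=\max_iU_i .\tag{3.3}$$
In the same way, $(-1)^i(-\Delta V)=U_i^{p-1}+O(Y_i^{p-1})$ on $S_i$.

Since $2<p\le4$, both $U_i^{p-2}Y_i^2$ and $U_iY_i^{p-1}$ are at most $C(U_iY_i)^{p/2}$ on $S_i$. Moreover,
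$$\sum_i\int(U_iY_i)^{p/2}+\sum_i\int_{\mathbb R^N\setminus S_i}U_i^p\le C\sum_id_i^{-N}\log d_i=o(\varepsilon).\tag{3.4}$$
Expanding $\|V\|^2=\int V(-\Delta V)$ and $\int|V|^p$ on each $S_i$ therefore gives
$$I(V)=m\beta+\frac12\sum_i\int_{S_i}U_i^{p-1}R_i+o(\varepsilon).$$
On $B_1(\xi_i)\subset S_i$ we have $U_j=(c_N+o(1))|\xi_j-\xi_i|^{2-N}$ for $j\ne i$. By convexity,
$$\sum_i(d_i+d_{i+1})^{2-N}\le2^{2-N}\varepsilon\le\varepsilon/4 .$$
Using $R_i\ge U_{i+1}-U_{i+2}\ge0$, we obtain for small $\varepsilon$
$$I(V)\ge m\beta+c_1\varepsilon,\qquad c_1>0.\tag{3.5}$$

Let $d(x)$ be the distance from $x$ to the line of the chain. The line has codimension $N-1\ge3$, so Hardy's inequality gives $\int w^2/d^2\le C\|w\|^2$. Also $W^{p-2}\le C/d^2$. On $S_i$ we have $|\Delta V+|V|^{p-2}V|\le CU_i^{p-2}Y_i$. The Cauchy–Schwarz inequality and (3.4) now give
$$|I'(V)w|\le C\Big(\sum_i\int_{S_i}U_i^{p-2}Y_i^2\Big)^{1/2}\Big(\int W^{p-2}w^2\Big)^{1/2}\le o(\sqrt\varepsilon)\,\|w\|.\tag{3.6}$$

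*Step 2: the second variation.* Let $\tau>0$. For all large $R$ and all $v\in H^1(B_R)$ with $\ell(v)=0$,
$$(p-1)\int_{B_R}U^{p-2}v^2\le q\int_{B_R}|\nabla v|^2+\tau\int_{B_R}\frac{v^2}{|x|^2}.\tag{3.7}$$
Otherwise, take counterexamples $v_n$ with $R_n\to\infty$ and left side equal to $1$. Then $\nabla v_n$ and $v_n/|x|$ are bounded in $L^2(B_{R_n})$. A local weak limit $v$ lies in $D$ and has $\ell(v)=0$. The left side passes to the limit because $U^{p-2}=O(|x|^{-4})$. Hence $v\ne0$, and $v$ violates (3.1).

Fix such an $R\ge\tau^{-1/2}$ and let $O=\bigcup_iB_{R\mu}(\xi_i)$. For small $\varepsilon$ these balls are disjoint, and $W=U_i$ on the $i$-th ball. Outside $O$ we have $W^{p-2}\le CR^{-2}d^{-2}$. Summing (3.7) over the balls and using Hardy's inequality gives
$$(p-1)\int W^{p-2}w^2\le q\int_O|\nabla w|^2+C\tau\|w\|^2 .\tag{3.8}$$

*Step 3: the linear term.* Return to the original scale. We claim that there are $\delta_m\to0$ such that
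$$\lambda_+|u|_2^2\le q\int_{\mathbb R^N\setminus O}|\nabla w|^2+\delta_m\tag{3.9}$$
whenever $\Pi u=0$ and $\varrho(u,z)\le1$.

Consider any sequence of such pairs with $m\to\infty$. Since $\mu\le C/m$, we have $|O|\to0$. By (3.3), the integral of $V^2$ over any fixed ball is $O(m\mu^2|\log\mu|)$, which tends to $0$. Along a subsequence, $w\rightharpoonup w_\infty$ in $D$, and so $u\to w_\infty$ in $L^2_{\rm loc}(\mathbb R^N)$. Therefore $w_\infty\in H$ and $\Pi w_\infty=0$. Also $1_{\mathbb R^N\setminus O}\nabla w\rightharpoonup\nabla w_\infty$ in $L^2$. The claim follows from (3.2) and weak lower semicontinuity.

*Step 4: conclusion.* We use the elementary inequality
$$\tfrac1p|V+w|^p\le\tfrac1p|V|^p+|V|^{p-2}Vw+(1+\tau)\tfrac{p-1}2|V|^{p-2}w^2+C_\tau|w|^p .$$
Together with (3.3), (3.5), (3.6), (3.8) and (3.9), it gives
$$J_{\lambda_+}(u)\ge m\beta+c_1\varepsilon-o(\sqrt\varepsilon)\|w\|+\tfrac12(1-q-C\tau)\|w\|^2-C_\tau\|w\|^p-\delta_m .$$
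Choose $\tau$ small, then $R$, and then $r_1$ small. ∎

## 4. A family that links the chains

### Constants

Since $\ell|_{\mathcal T}$ is invertible, the map
$$\Theta(\alpha,\nu,y)=\ell(\alpha U_{\nu,y}-U)$$
is a diffeomorphism onto its image on a closed ball $\mathcal N\subset\mathbb R^{N+2}$ of radius at most $1/4$ about $(1,1,0)$. There is $r_2\in(0,|U|_{L^p(B_1)})$ such that
$$|\alpha|\le2,\quad|\alpha U_{\nu,y}-U|_{L^p(B_1)}\le r_2\quad\Longrightarrow\quad(\alpha,\nu,y)\in\operatorname{int}\mathcal N.\tag{4.1}$$
Indeed, $U_{\nu,y}\rightharpoonup0$ when $(\nu,y)$ leaves every compact subset of $(0,\infty)\times\mathbb R^N$, and $\alpha U_{\nu,y}=U$ on $B_1$ only for $(\alpha,\nu,y)=(1,1,0)$.

Define $s_0$ by $3s_0=\int_{B_1}(U/3)^p$. Fix $r\le\min(r_1,1)$, independent of $m$, so small that $\varrho(u,z)\le r$ implies
$$|\xi_{j+1}-\xi_j|>2\mu,\qquad\big|(-1)^jT_{\mu,\xi_j}^{-1}u-U\big|_{L^p(B_1)}\le\frac{r_2}2,\qquad4^p|u-V_z|_p^p\le\frac{s_0}2\tag{4.2}$$
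for all $j$. This is possible by the Sobolev inequality and because, in Step 1 above, $0\le R_j\le C\varepsilon$ on $B_1(\xi_j)$. Put
$$\Lambda=\{u\in H:\ \Phi(u,z)=0\text{ and }\varrho(u,z)\le r\text{ for some }z\in Z_m\}.$$
Define $\Lambda'\subset\Lambda$ in the same way, with $\varrho(u,z)=r$.

### The family

We use the cycle of iterated antipodal pairs, familiar from the mod 2 cohomology of configuration spaces (see [H]).

Let $m=2^k$. Write each $i\in\{0,\dots,m-1\}$ as a binary word $i_1\dots i_k$, most significant digit first. Attach a unit vector $\omega_v\in S^{N-1}$ to each of the $m-1$ words $v$ of length less than $k$, and set
$$x_i(\omega)=r_0\sum_{l=1}^k4^{-l}(2i_l-1)\,\omega_{i_1\dots i_{l-1}} .$$
These points lie in $B_{r_0/3}$ and are at least $r_04^{-k}$ apart. The vector $\omega_v$ can be recovered linearly from them. It is a fixed positive multiple of the difference between the averages of $x_i$ over the words beginning with $v1$ and with $v0$.

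Let $\Delta=\{t\in[0,1]^m:\sum t_i=1\}$, let $B_E$ be the closed unit ball of $E$, and put
$$\tilde A=(S^{N-1})^{m-1}\times\Delta\times[\tfrac12,\tfrac32]^m\times B_E .$$
For small $\sigma>0$ and $0<\sigma'<\sigma/(4m)$, define
$$\gamma_0(\omega,t,\alpha,e)=e+\zeta\sum_i(-1)^i\alpha_iU_{\mu_i,x_i(\omega)},\qquad\mu_i=\sigma t_i+\sigma'.$$

For a word $v$ of length at most $k-2$, the *flip at $v$* replaces $\omega_v$ by $-\omega_v$ and, for every word $v'$, exchanges the entries of $(\omega,t,\alpha)$ indexed by $v0v'$ and $v1v'$. It permutes the triples $(x_i,t_i,\alpha_i)$ and preserves the parity of $i$. Hence it leaves $\gamma_0$ unchanged.

The flips generate a finite group. It acts freely, because the $x_i$ are distinct and determine $\omega$. The quotient $A$ of $\tilde A$ is a compact manifold with corners, and $\gamma_0$ descends to $A$. The boundary $\partial A$ consists of the points where some $t_i=0$, or some $\alpha_i\in\{\frac12,\frac32\}$, or $\|e\|=1$.

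**Lemma 5.** *Let $m=2^k$ be large and let $\sigma$ be small, depending on $m$. Let $\gamma_\theta:A\to H$, $0\le\theta\le1$, be a homotopy starting at $\gamma_0$. Suppose that $\gamma_\theta(A)\cap\Lambda'=\emptyset$ and $\gamma_\theta(\partial A)\cap\Lambda=\emptyset$ for all $\theta$. Then $\gamma_1(A)\cap\Lambda\ne\emptyset$.*

*Proof.* We have $\dim A+\dim Z_m=(N+2)m+\dim E$. So we may consider the mod 2 degree at $0$ of $(a,z)\mapsto\Phi(\gamma_\theta(a),z)$ on the open manifold
$$\mathcal O_\theta=\{(a,z)\in\operatorname{int}A\times Z_m:\ \varrho(\gamma_\theta(a),z)<r\}.$$

*Step 1: the degree is defined and independent of $\theta$.* Consider the zeros $(\theta,a,z)$ with $\varrho\le r$. By (4.2), the $L^p$ norm of $\gamma_\theta(a)$ on each $B_\mu(\xi_j)$ is bounded below. The image of the homotopy is compact in $L^p$, so $\mu$ is bounded below. Each $B_\mu(\xi_j)$ meets $\Omega$, we have $\mu\le C/m<1$, and the gaps exceed $2\mu$. Thus $z$ stays in a compact subset of $Z_m$, and these zeros form a compact set. By hypothesis, none of them has $\varrho=r$ or $a\in\partial A$. Homotopy invariance applies, and it remains to show that the degree is $1$ at $\theta=0$.

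In the remaining steps $m$ is fixed and $\sigma\to0$. The estimates are uniform in $\sigma'$.

*Step 2: a chart.* Let $\mathcal W\subset\tilde A\times Z_m$ be the set where $\omega_v\cdot e_1>0$ for all $v$ and
$$(\alpha_i,\nu_i,y_i):=\big(\alpha_i,\ \mu_i/\mu,\ (x_i-\xi_i)/\mu\big)\in\mathcal N\quad\text{for all }i .$$
For small $\sigma$, the coordinates $((\alpha_i,\nu_i,y_i)_i,e)$ map $\mathcal W$ homeomorphically onto $\mathcal N^m\times B_E$. To see this, we construct the inverse.

The scales are determined by $\mu=(\sigma+m\sigma')/\sum\nu_i$ and $t_i=(\nu_i\mu-\sigma')/\sigma>0$. Next, the points $x_i-\mu y_i$ must have a common component $\xi^\perp$ orthogonal to $e_1$. The linear map
$$(\xi^\perp,(\omega_v^\perp)_v)\mapsto(x_i^\perp-\xi^\perp)_i$$
is injective by the averaging formula, and hence bijective. So $\xi^\perp$ and the $\omega_v^\perp$ are uniquely determined, and they are $O(\sigma)$. The condition $\omega_v\cdot e_1>0$ now determines $\omega$. The points $\xi_i=x_i-\mu y_i$ are then in increasing order, with gaps bounded below independently of $\sigma$.

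The set $\mathcal W$ projects injectively to $A\times Z_m$, since a nontrivial relabelling moves some $x_i$ by at least $r_04^{-k}$, while $\mu=O(\sigma)$. In the above coordinates,
$$\Phi(\gamma_0(a),z)=\big(((-1)^i\Theta(\alpha_i,\nu_i,y_i))_i,\ e\big)+o(1)$$
uniformly. Hence the degree on $\operatorname{int}\mathcal W$ is $1$. The zeros in $\mathcal W$ tend to the centre of $\mathcal N^m\times B_E$. They therefore have $\varrho\to0$ and belong to $\mathcal O_0$.

*Step 3: there are no other zeros.* Take a sequence of zeros in $\mathcal O_0$ with $\sigma\to0$. It suffices to show that a subsequence has representatives in $\mathcal W$.

Fix $j$. Since $\mu\le C/m$ and $m$ is large, $|T_{\mu,\xi_j}^{-1}e|_{L^p(B_1)}\le r_2/2$. Along a subsequence, $T_{\mu,\xi_j}^{-1}(\zeta U_{\mu_i,x_i})\rightharpoonup0$ in $L^p(B_1)$ unless $(\mu_i/\mu,(x_i-\xi_j)/\mu)$ converges in $(0,\infty)\times\mathbb R^N$. The latter happens for at most one $i$, because the $x_i$ are separated.

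By (4.2), weak lower semicontinuity and (4.1), it does happen for some $i=\pi(j)$. Moreover, this $i$ has the parity of $j$, and eventually
$$\big(\alpha_i,\ \mu_i/\mu,\ (x_i-\xi_j)/\mu\big)\in\operatorname{int}\mathcal N .$$
As the gaps exceed $2\mu$, the map $\pi$ is injective, hence a permutation.

All the $x_i$ thus lie within $O(\sigma)$ of a line parallel to $e_1$, so $\omega_v=\pm e_1+O(\sigma)$. Applying flips from the empty word downwards, we arrange that the sign is $+$ for all $v$ of length at most $k-2$. The pairs $\{x_{2h},x_{2h+1}\}$ then appear from left to right in the order of $h$. So $\pi$ preserves each pair $\{2h,2h+1\}$. It also preserves parity, so it is the identity. This forces the sign $+$ for the words of length $k-1$ as well. The representative lies in $\mathcal W$.

By excision, the degree on $\mathcal O_0$ is $1$. ∎

## 5. Proof of Theorem 1

### A modified functional

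For $K,L>0$ set
$$g_K(s)=\frac{|s|^p}{1+|s/K|^p},\qquad h_L(s)=|s|^p-g_L(s),$$
$$M_K(u)=\int g_K(u),\qquad M^L(u)=\int h_L(u).$$
These measure the critical mass below height $K$ and above height $L$. Differentiation gives
$$0\le sg_K'\le pg_K,\qquad|g_K'|\le p\min(|s|,K)^{p-1},\qquad sh_L'\ge0,\qquad|h_L'|\le2p|s|^p/L.\tag{5.1}$$
Both $f=g_K$ and $f=h_L$ increase with $|s|$ and satisfy $f(s+s')\le4^p(f(s)+f(s'))$.

Fix a smooth nonincreasing $\chi:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,s_0]$ and to $0$ on $[2s_0,\infty)$. For $\lambda\in[\lambda_-,\lambda_+]$ define $C^1$ functionals on $H$ by
$$\mathcal F_\lambda(u)=J_\lambda(u)+(1+\lambda_+-\lambda)\,\chi(M_K(u))+\chi(M^L(u))-1,$$
$$\Psi(u)=\tfrac12|u|_2^2+\chi(M_K(u)).$$
Then $\mathcal F_{\lambda-h}=\mathcal F_\lambda+h\Psi$. The term with $M_K$ penalizes concentration of all the bubbles. The term with $M^L$ lowers the energy when one bubble is extremely concentrated.

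**Lemma 6.** *For every $\delta>0$ there are $C_\delta$ and $K_0$ with the following property. For $K\ge K_0$ and $L\ge L_0(K)$ there is a nonincreasing function $c:[\lambda_-,\lambda_+]\to(-\infty,C_\delta)$ with $c(\lambda_-)-c(\lambda_+)\le2\delta$. At each interior point $\lambda$ where $c$ is differentiable, there are $u_n\in H$ with*
$$\mathcal F_\lambda(u_n)\to c(\lambda),\qquad\mathcal F_\lambda'(u_n)\to0,\qquad\limsup\Psi(u_n)\le-c'(\lambda).$$

*Proof.* Choose $\kappa\in(0,1]$, independent of $m$, such that

- $\kappa\le c_0r^2$;
- $J_{\lambda_-}\le-\kappa$ on the unit sphere of $E$;
- $I(\alpha U)\le\beta-\kappa$ for $\alpha=\frac12$ and $\alpha=\frac32$.

We may assume $\delta<\kappa/3$. Fix $m=2^k$ so large that Lemma 5 applies and $\delta_m\le\delta$. Put $C_\delta=m\beta+1$. We now choose $\sigma,K,L,\sigma'$, in this order.

*Choice of $\sigma$.* The $x_i$ are separated and $\mu_i\le2\sigma$. So we can fix $\sigma$ so small that Lemma 5 applies and, for all $a$, $\sigma'$ and $\lambda$,
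$$J_\lambda(\gamma_0(a))\le J_\lambda(e)+\sum_iI(\alpha_iU)+\delta,\qquad|\gamma_0(a)|\ge\tfrac13U_{\mu_i,x_i}\ \text{ on }B_{\mu_i}(x_i).\tag{5.2}$$
Note that $J_\lambda(e)\le0$ and $I(\alpha_iU)\le\beta$.

*Choice of $K$.* At every point of $A$, some $\mu_i$ is at least $\sigma/m$. By (5.2) and the definition of $s_0$, there is $K_0$, independent of $\sigma'$, such that $M_K\ge2s_0$ on $\gamma_0(A)$ for all $K\ge K_0$.

*Choice of $L$.* Let $u\in\Lambda$, with a corresponding chain of scale $\mu$. By (3.3) and (4.2),
$$M_K(u)\le4^pm\,M_K(U_{\mu,0})+\frac{s_0}2,\qquad M^L(u)\le4^pm\,M^L(U_{\mu,0})+\frac{s_0}2 .$$
By scaling, $M_K(U_{\mu,0})\to0$ as $K\mu^{(N-2)/2}\to0$, and $M^L(U_{\mu,0})\to0$ as $L\mu^{(N-2)/2}\to\infty$. Hence, for $L\ge L_0(K)$, at least one of $M_K(u)$ and $M^L(u)$ is at most $s_0$. Consequently $\mathcal F_\lambda\ge J_\lambda\ge J_{\lambda_+}$ on $\Lambda$.

*Choice of $\sigma'$.* By (5.2), we can take $\sigma'$ so small that $M^L(\gamma_0(a))\ge2s_0$ whenever some $t_i=0$. At such points $\mathcal F_\lambda=J_\lambda-1$.

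With Lemma 4, these choices give, for all $\lambda\in[\lambda_-,\lambda_+]$,
$$\begin{aligned}
\mathcal F_\lambda&\le m\beta+\delta\ \text{ on }\gamma_0(A),&\qquad\mathcal F_\lambda&\le m\beta-\kappa+\delta\ \text{ on }\gamma_0(\partial A),\\
\mathcal F_\lambda&\ge m\beta-\delta\ \text{ on }\Lambda,&\mathcal F_\lambda&\ge m\beta+\kappa-\delta\ \text{ on }\Lambda'.
\end{aligned}\tag{5.3}$$

Let $\Gamma$ be the set of end maps of homotopies that start at $\gamma_0$, are constant on $\partial A$, and avoid $\Lambda'$. Put
$$c(\lambda)=\inf_{\gamma\in\Gamma}\max_A\mathcal F_\lambda\circ\gamma .$$
This function is nonincreasing. By (5.3), $\gamma_0\in\Gamma$ and $\gamma_0(\partial A)\cap\Lambda=\emptyset$. Lemma 5 then gives $|c(\lambda)-m\beta|\le\delta$.

Suppose $c'(\lambda)$ exists. For small $h>0$, choose $\gamma\in\Gamma$ with $\max\mathcal F_{\lambda-h}\circ\gamma\le c(\lambda-h)+h^2$. Then $\max\mathcal F_\lambda\circ\gamma\le c(\lambda)+\epsilon$, where $\epsilon=(1-c'(\lambda))h$. On the set $S=\gamma(A)\cap\{\mathcal F_\lambda\ge c(\lambda)-h^2\}$ we have
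$$\Psi=\frac{\mathcal F_{\lambda-h}-\mathcal F_\lambda}h\le-c'(\lambda)+o(1).$$

We claim that some $u$ within distance $2\sqrt\epsilon$ of $S$ satisfies $|\mathcal F_\lambda(u)-c(\lambda)|\le2\epsilon$ and $\|\mathcal F_\lambda'(u)\|<8\sqrt\epsilon$. Otherwise the quantitative deformation lemma [W, Lemma 2.3] gives a deformation that does not increase $\mathcal F_\lambda$, fixes $\{\mathcal F_\lambda<c(\lambda)-2\epsilon\}$, and carries $S$ into $\{\mathcal F_\lambda\le c(\lambda)-\epsilon\}$. By (5.3), the deformed map belongs to $\Gamma$. Its maximum is below $c(\lambda)$, a contradiction.

Finally, $\Psi$ is Lipschitz on bounded subsets of $L^2(\Omega)$, since $g_K'$ is bounded. Letting $h\to0$ gives the required sequence. ∎

### Removing the modification

Put $T=(1+\lambda_+-\lambda_-)\max|\chi'|$ and $C_*=2(1+pT)^{2/(p-2)}$. These constants do not depend on $\delta$. Fix $\eta\in(0,1)$. Let $\mathcal B$ be the set of $\lambda\in(\lambda_-,\lambda_+)$ for which (BN) has no solution with $0<|u|_2^2\le C_*\eta$. We show that $\mathcal B$ is a null set. Fix $\delta>0$.

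**Claim.** *If $\lambda\in\mathcal B$, then for all $K\ge K(\lambda)$ and all $L\ge L(\lambda,K)$,*
$$\inf\{\|\mathcal F_\lambda'(u)\|:\ \mathcal F_\lambda(u)\le C_\delta,\ \Psi(u)\le\eta\}>0.\tag{5.4}$$

Suppose that, for a given $K$, (5.4) fails along a sequence $L_n\to\infty$. Choose corresponding $u_n$ with $\mathcal F_\lambda'(u_n)\to0$. Since $\chi'\le0$, (5.1) gives
$$p\mathcal F_\lambda(u)-\mathcal F_\lambda'(u)u\ge(\tfrac p2-1)\big(\|u\|^2-\lambda|u|_2^2\big)-p .$$
So $\limsup\|u_n\|$ is bounded independently of $K$. Also, $\Psi(u_n)<1$ forces $M_K(u_n)>s_0$.

Let $u_K$ be a weak limit of a subsequence. The functional $M_K$ is weakly sequentially continuous on $H$, so $u_K\ne0$. Moreover $|u_K|_2^2\le2\eta$. By (5.1), $h_{L_n}'(u_n)\to0$ in $L^1$. Passing to the limit gives
$$-\Delta u_K=\lambda u_K+|u_K|^{p-2}u_K+b_K\,g_K'(u_K)\qquad\text{for some }b_K\in[0,T].$$

Now suppose this happens for arbitrarily large $K$. By (5.1), the nonlinearities $|s|^{p-2}s+b_Kg_K'(s)$ satisfy the hypotheses of Lemma 3. So along a subsequence $u_K\rightharpoonup u\ne0$ and $b_K\to b$. Since $g_K'(s)\to p|s|^{p-2}s$ locally uniformly and $|g_K'(s)|\le p|s|^{p-1}$, we get
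$$-\Delta u=\lambda u+(1+pb)|u|^{p-2}u .$$
Then $v=(1+pb)^{1/(p-2)}u$ solves (BN), with $0<|v|_2^2\le C_*\eta$. This contradicts $\lambda\in\mathcal B$ and proves the claim.

Lebesgue outer measure $|\cdot|^*$ is continuous along increasing unions. We can therefore choose $K\ge K_0$, and then $L\ge L_0(K)$, so that (5.4) holds on a subset of $\mathcal B$ of outer measure at least $\frac12|\mathcal B|^*$. By Lemma 6, $-c'\ge\eta$ at almost every point of this subset. Hence
$$\tfrac12\eta\,|\mathcal B|^*\le\int_{\lambda_-}^{\lambda_+}(-c')\le c(\lambda_-)-c(\lambda_+)\le2\delta .$$
As $\delta$ is arbitrary, $\mathcal B$ is null.

Take a sequence $\eta\to0$, and cover the positive non-eigenvalues by countably many intervals $(\lambda_-,\lambda_+)$. For almost every $\lambda>0$ we obtain solutions $u_n\ne0$ with $|u_n|_2\to0$. By Lemma 3, no subsequence is bounded in $H$. Thus
$$J_\lambda(u_n)=\tfrac1N|u_n|_p^p=\tfrac1N\big(\|u_n\|^2-\lambda|u_n|_2^2\big)\to\infty .$$

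### The solutions change sign

Let $f(s)=\lambda s+s^{p-1}$. The quotient $f(s)/s^{p-1}$ decreases to $1$, so two known estimates apply to positive solutions $u$ of (BN).

- There is a fixed neighbourhood of $\partial\Omega$ on which $u\le C|u|_1$. This is the moving-plane boundary estimate of [DLN].
- If $\overline{B_{3R}(x)}\subset\Omega$ and $\sup_{B_R(x)}u\ge1$, then $\sup_{B_R(x)}u\cdot\inf_{B_{2R}(x)}u\le C(N,\lambda,R)$. This is the Harnack-type inequality of [LZ].

Green's representation gives $\inf_{B_{2R}(x)}u\ge c\int_{B_R(x)}u^{p-1}$. The second estimate therefore bounds $\int_{B_R(x)}u^p$. By a finite covering, positive solutions that are bounded in $L^1$ are bounded in $L^p$. The same holds for negative solutions. Since $|u_n|_2\to0$ and $|u_n|_p\to\infty$, the solution $u_n$ changes sign for large $n$. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Now $N=3$. Stereographic projection identifies $D$ with $H^1(S^3)$. The group $\mathcal G$ of orientation-preserving Möbius transformations acts on $D$ by isometries that preserve $I$. Each $g\in\mathcal G$ is uniquely of the form $g=T_{\mu,\xi}R$ with $R\in SO(4)$, and $(\mu,\xi,R)$ are smooth global coordinates.

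We use the following result of del Pino, Musso, Pacard and Pistoia [dPMPP] (existence) and Musso and Wei [MW] (nondegeneracy).

> There are sign-changing solutions $Q\in D$ of $-\Delta Q=Q^5$ in $\mathbb R^3$, with arbitrarily large $I(Q)$, for which $\mathcal K=\ker I''(Q)$ is the tangent space at $Q$ of the orbit $\mathcal GQ$.

Fix one such $Q$. It is smooth on $S^3$, as are the elements of $\mathcal K$. It suffices to find, for all small $\lambda$, a sign-changing solution $u_\lambda$ with $J_\lambda(u_\lambda)\to I(Q)$ as $\lambda\to0$. Theorem 2 then follows by using $k$ profiles with distinct energies.

Let $P:D\to H$ be the orthogonal projection, and put
$$d(g)=\|gQ-PgQ\|,\qquad n(g)=|PgQ|_2,$$
$$\mathcal G_s=\{T_{\mu,\xi}R:\ \xi\in\Omega,\ \mu\le s\operatorname{dist}(\xi,\partial\Omega)\}.$$
The function $n$ is bounded. In Steps 1 and 2, $o(1)$ tends to $0$ as $s\to0$, uniformly on $\mathcal G_s$.

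*Step 1: reduction.* The range of the projection $P_g=g^{-1}Pg$ contains $R^{-1}H^1_0(B_{1/s})$. Since $SO(4)$ is compact, $P_g\to\mathrm{Id}$ strongly as $s\to0$, uniformly on $\mathcal G_s$. In particular, $d=o(1)$.

Let $Y_g=H\cap(g\mathcal K)^\perp$. The projection $\Pi_g$ onto $g^{-1}Y_g$ equals $P_g$ minus the projection onto $P_g\mathcal K$. It therefore converges strongly to the projection $\Pi_\infty$ onto $\mathcal K^\perp$.

Write $I''(Q)=\mathrm{Id}-\mathcal C$, with $\mathcal C$ compact and self-adjoint. Then
$$\|\Pi_g\mathcal C\Pi_g-\Pi_\infty\mathcal C\Pi_\infty\|=o(1),\qquad\|\mathcal C(\mathrm{Id}-P_g)\|=o(1).\tag{6.1}$$
The operator $\mathrm{Id}-\Pi_\infty\mathcal C\Pi_\infty$ is invertible. On $H$, the form $J_\lambda''(PgQ)$ differs from $I''(gQ)$ by $O(d+\lambda)$. So for small $s$ and $\lambda$ it is uniformly invertible on $Y_g$.

Expand at the critical point $gQ$ of $I$, using (6.1) and $gQ-PgQ\perp H$. This gives
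$$\|J_\lambda'(PgQ)\|_{H^*}\le o(1)\,d+C\lambda n,\qquad J_\lambda(PgQ)=I(Q)+(\tfrac12+o(1))\,d^2-\tfrac\lambda2n^2 .$$
By the contraction principle, there is a unique small $w(g)\in Y_g$ such that $J_\lambda'(u(g))$ vanishes on $Y_g$, where $u(g)=PgQ+w(g)$. It satisfies $\|w\|\le o(1)d+C\lambda n$. It depends smoothly on $g$ by the implicit function theorem.

For small $s$ and $\lambda$, the function $\phi(g)=J_\lambda(u(g))-I(Q)$ therefore satisfies
$$\tfrac14d^2-\lambda n^2\le\phi\le d^2-\tfrac\lambda4n^2\qquad\text{on }\mathcal G_s.\tag{6.2}$$

*Step 2: interior critical points of $\phi$ give solutions.* By nondegeneracy, $\mathcal K$ has an orthonormal basis $Z_i=X_iQ$ with the $X_i$ in the Lie algebra of $\mathcal G$. On $H$ we have $J_\lambda'(u(g))=\sum_jc_j\langle gZ_j,\cdot\rangle$ for some numbers $c_j$. Differentiate $\phi$ and the relations $\langle w(g),gZ_j\rangle=0$ along $g\exp(tX_i)$. At a critical point this gives
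$$0=\sum_jc_j\big(\langle P_gZ_i,Z_j\rangle-\langle w,gX_iZ_j\rangle\big)=\sum_jc_j\big(\delta_{ij}+o(1)+O(\lambda)\big).$$
Hence all the $c_j$ vanish, and $u(g)$ solves (BN).

Now fix $s$ small enough for Steps 1 and 2. We also require that every point of $\partial\Omega$ has an exterior tangent ball of radius $s\operatorname{diam}\Omega$.

*Step 3: $\inf\phi<0$.* Here we use the far-field cancellation of [MM, SWY1]. Since $Q$ changes sign, some $R\in SO(4)$ moves one of its zeros on $S^3$ to the point at infinity. The Kelvin transform of $Q_0=RQ$ is then smooth and vanishes at the origin. Hence
$$Q_0(x)=O(|x|^{-2}),\qquad\nabla Q_0(x)=O(|x|^{-3}),$$
and in particular $Q_0\in L^2(\mathbb R^3)$. For $g=T_{\mu,0}R$ and small $\mu$ we get
$$d(g)\le\|(1-\zeta)gQ\|\le C\mu^{3/2},\qquad n(g)\ge|gQ|_{L^2(\Omega)}-Cd(g)\ge c\mu .$$
By (6.2), $\phi(g)\le C\mu^3-c'\lambda\mu^2$ with $c'>0$. This is negative for small $\mu$.

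*Step 4: the infimum is attained in the interior.* If $\mu\to0$, then $gQ\rightharpoonup0$. So $n(g)\to0$, and $\liminf\phi\ge0$ by (6.2). A minimizing sequence therefore stays in a compact set $\mathcal G_s\cap\{\mu\ge\mu_0\}$, and the infimum is attained.

Suppose $g$ lies on the boundary $\mu=s\operatorname{dist}(\xi,\partial\Omega)$. Then the complement of $(\Omega-\xi)/\mu$ contains a unit ball $B_1(y)$ with $|y|\le1+1/s$. Since $PgQ$ vanishes outside $\Omega$,
$$d(g)\ge\min\{|\nabla(RQ)|_{L^2(B_1(y))}:\ R\in SO(4),\ |y|\le1+1/s\}.$$
This minimum is positive by unique continuation, and it does not depend on $\lambda$. By (6.2), $\phi>0$ on the boundary for small $\lambda$. The minimum point $g$ is therefore interior, and $u_\lambda=u(g)$ solves (BN).

At the minimum, (6.2) gives $d^2\le4\lambda n^2$. Hence $\|u_\lambda-gQ\|=O(\sqrt\lambda)$. As $\lambda\to0$, it follows that $J_\lambda(u_\lambda)\to I(Q)$ and $|u_\lambda^\pm|_6\to|Q^\pm|_6>0$. So $u_\lambda$ changes sign for small $\lambda$. Theorem 2 is proved. ∎
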